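\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\kp}[2]{\langle #1,#2\rangle}
\newcommand{\pb}[2]{\{#1,#2\}}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{question}{Question}
\newtheorem*{theorem*}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Universal configuration spaces]{Integrable Geodesic Flows \& Universal Configuration Spaces}
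\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected finite complex is dominated, on the fundamental group and on homology with arbitrary coefficients, by a closed Riemannian manifold whose geodesic flow is completely integrable. The metric is real-analytic and locally homogeneous, and the integrals are smooth and independent on an open set of full measure. The finite covers of a single manifold suffice for all complexes of a given dimension. In particular, the cohomology ring of any closed manifold embeds in that of the configuration space of a completely integrable Tonelli Hamiltonian. The examples can be chosen to have no invariant Lagrangian graph other than the zero section.
\end{abstract}
\maketitle

\section{Introduction}

Complete integrability is a strong constraint on a Hamiltonian flow. When the phase space is a cotangent bundle and the Hamiltonian is \emph{Tonelli}, that is, strictly convex and superlinear in the momenta, the flow is tied to the topology of the base through its action-minimizing orbits. This leads to a question that goes back to Kozlov \cite{Ko}, and which is one of the motivations of the work of Butler and Sorrentino \cite{BS}; see \cite{BJ} for a survey.

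\begin{question}\label{q:1}
What does the integrability of a Tonelli Hamiltonian imply about the topology of its configuration space?
\end{question}

We use the following notion of integrability.

\begin{definition}[Complete integrability]
A smooth Hamiltonian $H:T^*M\to\R$ is \emph{completely integrable} if it belongs to a family of $\dim M$ functions of class $C^\infty$ on $T^*M$ that Poisson-commute pairwise and whose differentials are independent on an open set of full measure.
\end{definition}

When the integrals are analytic, the classical answer to Question \ref{q:1} is very restrictive.

\begin{theorem*}[Kozlov \cite{Ko}, Taimanov \cite{Ta}]
Let $M$ be a closed real-analytic Riemannian manifold whose geodesic flow is completely integrable with real-analytic integrals. Then $\pi_1(M)$ is virtually abelian and $b_1(M)\le\dim M$.
\end{theorem*}

Recent work shows that such flows also have zero topological entropy \cite{CJ,LLZ}. Butler and Sorrentino \cite{BS} obtain strong restrictions on $M$ without analyticity, provided that an Aubry set lies in the regular set of the integrals. With no such proviso, smooth integrals allow more: Butler \cite{Bu1} found integrable geodesic flows on nilmanifolds, and Bolsinov and Taimanov \cite{BT1,BT2} on mapping tori of hyperbolic toral automorphisms. These manifolds have polycyclic fundamental groups and small homology. It was conjectured that homological restrictions survive in general: that $b_k(M)\le\binom{\dim M}{k}$ \cite[Conjecture 1]{BT2}, and that $b_1(M)\le\dim M$ even if the integrals do not commute \cite[Section 1.1]{BS}.

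A restriction of this kind says that $M$ cannot be mapped essentially onto a space that is too complicated. Let us make this precise.

\begin{definition}[Domination]
A map $f:M\to K$ of path-connected spaces is a \emph{domination} if it is surjective on fundamental groups and the induced map of singular chain complexes has a right inverse up to chain homotopy. We then say that $M$ \emph{dominates} $K$.
\end{definition}

A domination is split surjective on homology and split injective on cohomology, for every coefficient group. Dominations can be composed, and a map with a right homotopy inverse is a domination. A manifold with polycyclic fundamental group, for example, dominates no closed manifold of negative curvature. Question \ref{q:1} therefore contains

\begin{question}\label{q:2}
Which finite complexes are dominated by the configuration space of a completely integrable Tonelli Hamiltonian?
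\end{question}

\subsection{Results}

The answer is that all of them are, even if one admits only the geodesic flows of real-analytic metrics.

\begin{theorem}[Universality]\label{thm:main}
For each $n\ge2$ there is a closed, aspherical, locally homogeneous Riemannian manifold $M_n$, of dimension $n+2(n+1)^2$, such that:
\begin{enumerate}
\item the geodesic flow of $M_n$, and hence of each of its finite covers, is completely integrable;
\item every compact connected polyhedron $K\subset\R^n$ is dominated by a finite cover of $M_n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $K$ be a connected finite CW complex, for instance a closed connected smooth manifold. There is a closed real-analytic Riemannian manifold $M$, whose dimension depends only on $\dim K$ and whose geodesic flow is completely integrable, such that:
\begin{enumerate}
\item $\pi_1(K)$ is a quotient of $\pi_1(M)$, and $H_*(K;\Z)$ is a direct summand of $H_*(M;\Z)$;
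\item for every commutative coefficient ring, the cohomology ring of $K$ is a subring of that of $M$;
\item the zero section is the only invariant $C^1$ Lagrangian graph in $T^*M$.
\end{enumerate}
\end{corollary}

\begin{remark*}
(i) Thus no quotient group, no torsion in homology, and no non-vanishing of cup products or Steenrod operations can obstruct smooth integrability. The simplest case, in which $K$ is a wedge of circles, already contradicts the two conjectures above. At the other extreme, $K$ may be a closed hyperbolic manifold of any dimension, a locally symmetric space of higher rank, or a simply connected rationally hyperbolic manifold.

(ii) Item (iii) of the corollary bears on the first question of \cite{BS}, which asks when a system has invariant Lagrangian graphs. Complete integrability need not produce one in any non-zero cohomology class, however large $H^1(M;\R)$ is.

(iii) Theorem \ref{thm:main} settles Question \ref{q:2}, but not the whole of Question \ref{q:1}. Our manifolds are aspherical and have larger dimension than $K$. We do not decide whether every closed manifold itself carries a smooth metric with completely integrable geodesic flow.
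\end{remark*}

The manifolds $M_n$ come from a general construction. Let $\F$ be a totally real number field of degree $d$, with ring of integers $\cO$. Let $q$ be a quadratic form on $\F^{n+1}$, $n\ge2$, that has signature $(n,1)$ at one real place and is positive definite at the others. Let $\Gamma<\SO(q,\cO)$ be a torsion-free subgroup of finite index that preserves the sheet $\Hy^n$ of the hyperboloid $q=-1$. We call $N=\Gamma\backslash\Hy^n$ a \emph{standard arithmetic hyperbolic manifold}. It is closed whenever $d\ge2$; see \cite[Section 6.3]{WM}.

\begin{theorem}\label{thm:bundle}
Let $N$ be a closed standard arithmetic hyperbolic $n$-manifold. There is a torus bundle $M\to N$, with fibres of dimension $d(n+1)^2$, and a locally homogeneous metric on $M$ such that:
\begin{enumerate}
\item the bundle has a section which is a totally geodesic isometric embedding of $N$;
\item the geodesic flow of $M$ is completely integrable;
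\item if $n$ is even, the zero section is the only invariant $C^1$ Lagrangian graph in $T^*M$.
\end{enumerate}
The construction commutes with passage to finite covers of $N$.
\end{theorem}

In particular, the Anosov geodesic flow of $N$ is a subsystem of a completely integrable one.

\subsection{Methodological remarks}

Two ideas in the proof of Theorem \ref{thm:bundle} come from \cite{Bu1,BT1}. The momenta along the fibres of a flat torus bundle confine the motion on the base; and these multivalued momenta can be replaced by smooth functions that are invariant under the monodromy. In those papers the base is a circle, so the confined motion is automatically integrable. Over a base of dimension $n$ we need a monodromy that acts properly on almost all momenta, and a confining potential that is integrable in $n$ degrees of freedom. Both are supplied by $n+1$ copies of the standard representation of $\SO(n,1)$. The confined motion is then the Neumann system on $\Hy^n$, whose integrability is classical \cite{Mo,Sa}. This may be compared with the quotients of $\mathrm{SL}_2(\R)$ studied in \cite{BVY}, where an open set of momenta fails to confine and the flow is chaotic there.

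To obtain Theorem \ref{thm:main}, we show that the finite covers of a single $N$ dominate all compact connected polyhedra in $\R^n$. We start from the degree-one map from an arithmetic manifold to a torus that underlies the strict hyperbolization of Charney and Davis \cite{CD}; the arithmetic behind it goes back to Millson and Raghunathan \cite{MR}. As in Ontaneda's work \cite{On}, we arrange for the hypersurfaces involved to have wide collars. A local-to-global argument, in the spirit of \cite{BC}, shows that the preimage of \emph{any} finite cubical complex is then aspherical and convex cocompact, with no curvature condition on links. The retraction theorem of Bergeron, Haglund and Wise \cite{BHW} completes the proof. The idea that the finite covers of one manifold can realise all homology classes, up to multiples, is due to Gaifullin \cite{Ga}. Embeddings of arbitrary cohomology rings in those of manifolds of pinched negative curvature appear in \cite{On,LR}.

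\section{The Neumann system and its integrals of motion}\label{sec:neumann}

This section recalls the integrals of Uhlenbeck and Moser \cite{Mo}, in a form that is polynomial in the potential. We include the short proof.

Let $\kp{\cdot}{\cdot}$ be a bilinear form of signature $(n,1)$ on $\R^{n+1}$, and let $\Hy^n$ be one sheet of $\{\kp xx=-1\}$. We use this form to identify covectors with vectors, so that
\[
T^*\Hy^n=\{(x,y):x\in\Hy^n,\ \kp xy=0\}.
\]
For a self-adjoint operator $A$ and $j\ge1$, put
\begin{equation}\label{eq:f}
f_j=\kp{A^jx}{x}-\frac12\sum_{k+l=j-1}\Bigl(\kp{A^kx}{x}\kp{A^ly}{y}-\kp{A^kx}{y}\kp{A^lx}{y}\Bigr).
\end{equation}
On $T^*\Hy^n$ one has $f_1=\frac12\kp yy+\kp{Ax}{x}$, the Hamiltonian of the \emph{Neumann system}.

\begin{proposition}\label{prop:neumann}
The functions $f_j$ Poisson-commute on $T^*\Hy^n$. If $A$ has an orthonormal eigenbasis with distinct eigenvalues, then $df_1,\dots,df_n$ are independent at some point.
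\end{proposition}

\begin{proof}
We first work on $\R^{n+1}\times\R^{n+1}$, with the canonical bracket
\[
\pb fg=\kp{\nabla_xf}{\nabla_yg}-\kp{\nabla_yf}{\nabla_xg}.
\]
For large $z$, let $R_z=(z-A)^{-1}$ and
\[
a=\kp{R_zx}{x},\quad b=\kp{R_zx}{y},\quad c=\kp{R_zy}{y}-2,\quad \Phi=\tfrac12(b^2-ac).
\]
Then $f_j$ is the coefficient of $z^{-j-1}$ in $\Phi$. Let a tilde denote the same functions at a second value $\tilde z$, and put $\tau=(\tilde z-z)^{-1}$. The identity $R_zR_{\tilde z}=\tau(R_z-R_{\tilde z})$ gives $\pb a{\tilde a}=\pb b{\tilde b}=\pb c{\tilde c}=0$ and
\begin{align*}
\pb a{\tilde b}&=-\pb b{\tilde a}=2\tau(a-\tilde a),\\
\pb a{\tilde c}&=-\pb c{\tilde a}=4\tau(b-\tilde b),\\
\pb b{\tilde c}&=-\pb c{\tilde b}=2\tau(c-\tilde c).
\end{align*}
Hence
\[
\pb a{\tilde\Phi}=2\tau(a\tilde b-\tilde ab),\quad
\pb b{\tilde\Phi}=\tau(a\tilde c-\tilde ac),\quad
\pb c{\tilde\Phi}=2\tau(b\tilde c-\tilde bc),
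\]
and therefore
\[
\pb\Phi{\tilde\Phi}=b\pb b{\tilde\Phi}-\tfrac12c\pb a{\tilde\Phi}-\tfrac12a\pb c{\tilde\Phi}=0.
\]
The function $\Phi$ is unchanged by the maps $y\mapsto y+tx$, which form the Hamiltonian flow of $\kp xx$. Since $T^*\Hy^n$ is a component of the symplectic reduction by this flow at the level $-1$, the $f_j$ commute on $T^*\Hy^n$.

Let $u_0,\dots,u_n$ be an eigenbasis, with $\kp{u_i}{u_i}=\epsilon_i=\pm1$ and distinct eigenvalues $\alpha_i$. For $x=\sum\xi_iu_i$ we have $\kp{A^jx}{x}=\sum\epsilon_i\alpha_i^j\xi_i^2$. By Vandermonde's determinant, these functions, for $j=0,\dots,n$, have independent differentials on $\R^{n+1}$ wherever no $\xi_i$ vanishes. The first of them defines $\Hy^n$, and the others are the $f_j(x,0)$. This proves the second assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:bundle}}

Let $N=\Gamma\backslash\Hy^n$ be as in the theorem, and let $\kp\cdot\cdot$ be the bilinear form of $q$ at its indefinite place. The group $\Gamma$ acts by left multiplication on
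\[
W=\Mat_{n+1}(\F)\otimes_\Q\R=\Mat_{n+1}(\R)\oplus W',
\]
where the first summand corresponds to the indefinite place and $W'$ to the other places. It preserves the lattice $\Lambda=\Mat_{n+1}(\cO)\subset W$. It also preserves a Euclidean norm on $W'$, obtained by summing the definite conjugates of $q$ over the columns. Let $m=\dim W=d(n+1)^2$, and write a point of $W$ as $w=(w_0,\dots,w_n,w')$, where $w_0,\dots,w_n\in\R^{n+1}$ are the columns of its first component.

For $x\in\Hy^n$, let $s_xv=v+2\kp vx x$. This is a self-adjoint involution, and
\[
|v|_x^2=\kp{s_xv}{v}=\kp vv+2\kp vx^2
\]
is positive definite. Give $\Hy^n\times W$ the real-analytic metric
\begin{equation}\label{eq:metric}
\kp{dx}{dx}+\sum_{i=0}^n|dw_i|_x^2+|dw'|^2 .
\end{equation}
It is invariant under the translations of $W$, and under the identity component of $\SO(n,1)$ acting diagonally on $(x,w_0,\dots,w_n)$. It is therefore homogeneous. It is also invariant under $\Gamma$, so it descends to
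\[
M=(\Lambda\rtimes\Gamma)\backslash(\Hy^n\times W).
\]
This is a closed aspherical manifold, and a bundle over $N$ with fibre $W/\Lambda$.

Let $\mu=(\mu_0,\dots,\mu_n,\mu')\in W^*$ be the momentum conjugate to $w$. As before we regard each $\mu_i$ as a vector, so $\gamma\in\Gamma$ sends $\mu_i$ to $\gamma\mu_i$. Because $s_x^{-1}=s_x$, the norm $|\cdot|_x$ is its own dual. Define a self-adjoint operator by $A_\mu v=\sum_i\kp{\mu_i}{v}\mu_i$. The geodesic Hamiltonian of \eqref{eq:metric} is then
\begin{equation}\label{eq:H}
H=\tfrac12\kp yy+\kp{A_\mu x}{x}+\tfrac12\sum_{i=0}^n\kp{\mu_i}{\mu_i}+\tfrac12|\mu'|^2 .
\end{equation}
Thus $\mu$ is conserved on the universal cover, and for fixed $\mu$ the motion on $\Hy^n$ is a Neumann system. The components of $\mu$ do not descend to $T^*M$. The next lemma provides substitutes for them.

\begin{lemma}\label{lem:flat}
There is a $\Gamma$-invariant $C^\infty$ map $G:W^*\to\R^m$ whose differential is invertible on an open set of full measure.
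\end{lemma}

\begin{proof}
Let $\Omega\subset W^*$ be the set on which the matrix $\hat\mu$ with columns $\mu_0,\dots,\mu_n$ is invertible. It is open, invariant and of full measure, and $\Gamma$ acts freely on it. The group $\Gamma$ is discrete in $\mathrm{SL}_{n+1}(\R)$, and $\|\gamma\hat\mu\|\ge\|\gamma\|/\|\hat\mu^{-1}\|$. Hence the translates of a compact subset of $\Omega$ form a locally finite family \emph{in all of $W^*$}. In particular, $\Omega\to\Gamma\backslash\Omega$ is a covering of manifolds.

Choose an open subset of $\Omega$ that projects injectively onto a set of full measure, and apply Vitali's covering theorem to it. This gives closed round balls $B_1,B_2,\dots\subset\Omega$ whose translates $\gamma B_l$ are pairwise disjoint and cover $W^*$ up to a null set.

Identify $B_l$ affinely with the unit ball of $\R^m$, and consider on it the map
\[
u\longmapsto\exp\Bigl(-\frac1{1-|u|^2}\Bigr)\,u .
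\]
Its Jacobian is analytic in the open ball and is non-zero at the centre, so it is non-zero almost everywhere. Extend the map $\Gamma$-invariantly to $\Gamma B_l$, and by zero elsewhere. By local finiteness the result, $G_l$, is smooth on $W^*$. Choose $t_l>0$ so that $t_lG_l$ has $C^l$ norm at most $2^{-l}$ on the ball of radius $l$ about the origin of $W^*$. Then $G=\sum_lt_lG_l$ is smooth and invariant, and it equals $t_lG_l$ on each $\gamma B_l$.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:bundle})]
The map $(x,w)\mapsto(x,-w)$ is an isometry of \eqref{eq:metric} with fixed set $\Hy^n\times\{0\}$. This proves (i). The assertion about finite covers is clear from the construction.

Let $F_j$ be the function \eqref{eq:f} with $A=A_\mu$. It does not depend on $w$, and it is $\Gamma$-invariant because $A_{\gamma\mu}=\gamma A_\mu\gamma^{-1}$. So the $n+m=\dim M$ functions given by
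\begin{equation}\label{eq:integrals}
H,\ F_2,\ \dots,\ F_n\quad\text{and the components of }G(\mu)
\end{equation}
descend to smooth functions on $T^*M$. The bracket of two functions that do not depend on $w$ is their bracket on $T^*\Hy^n$, with $\mu$ held fixed. By \eqref{eq:H}, $H-F_1$ depends only on $\mu$. Proposition \ref{prop:neumann} therefore shows that the functions \eqref{eq:integrals} commute.

Take $\mu_i=\lambda_iu_i$, where $(u_i)$ is an orthonormal basis and the $\lambda_i$ are distinct and positive. Then $A_\mu u_i=\kp{u_i}{u_i}\lambda_i^2u_i$, and these eigenvalues are distinct. By Proposition \ref{prop:neumann}, the analytic map $(H,F_2,\dots,F_n,\mu)$ is a submersion at some point of the connected manifold $T^*(\Hy^n\times W)$. Hence it is a submersion on an open set of full measure. Together with Lemma \ref{lem:flat}, this proves (ii).

Let us prove (iii). The Hamiltonian is constant on an invariant Lagrangian graph. If such a graph is not the zero section, it is thus the graph of a closed $1$-form without zeros. By Tischler's theorem \cite{Ti}, there is then a fibration $p:M\to S^1$.

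The restriction of $p_*:\Lambda\rtimes\Gamma\to\Z$ to $\Lambda$ extends to a $\Gamma$-invariant linear form on $W$. A cocompact lattice fixes no non-zero vector of $\R^{n+1}$. Since fixed vectors are the solutions of linear equations over $\F$, the Galois conjugate representations have none either. All these representations are self-dual, so the linear form vanishes.

It follows that $p$ is homotopic to a map that factors through $N$. Let $M_\infty$ and $N_\infty$ be the pull-backs of the covering $\R\to S^1$ to $M$ and $N$. The space $M_\infty$ has the homotopy type of the compact fibre of $p$, and by (i) it retracts onto $N_\infty$. So $H_*(N_\infty;\Q)$ is finite-dimensional, and the Wang sequence gives $\chi(N)=0$. When $n$ is even, this contradicts the Chern--Gauss--Bonnet theorem.
\end{proof}

\section{Arithmetic groups, walls and cubical complexes}\label{sec:walls}

From now on $\F=\Q(\sqrt2)$, $\cO=\Z[\sqrt2]$, $\varepsilon=1+\sqrt2$ and
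\[
q=-\varepsilon x_0^2+x_1^2+\dots+x_n^2 .
\]
A prime denotes Galois conjugation; the form $q'$ is positive definite. Let $e_0,\dots,e_n$ be the standard basis. For an integer $\ell\ge3$, the group
\[
\Gamma(\ell)=\{g\in\SO(q,\cO):g\equiv1\bmod\ell\}
\]
is torsion-free by Minkowski's lemma. The three lemmas of this section are a version of the constructions in \cite{MR,CD}. We prove them because we need the width of the collars and the congruence condition at the same time.

\begin{lemma}\label{lem:spin}
If $\ell$ is divisible by a sufficiently high power of $2$, then $\Gamma(\ell)$ preserves $\Hy^n$.
\end{lemma}

\begin{proof}
Let $\theta(g)\in\F^\times/\F^{\times2}$ be the spinor norm of $g\in\Gamma(\ell)$. The element $g$ preserves $\Hy^n$ if and only if $\theta(g)$ is positive at the indefinite place.

The lattice $\cO^{n+1}$ is unimodular, so $\theta(g)$ has even valuation at each prime that does not divide $2$ \cite[92:5]{OM}. Over the completion $\Q_2(\sqrt2)$ the kernel of the spinor norm is open. Hence $\theta(g)$ is a square in $\Q_2(\sqrt2)$ if a high enough power of $2$ divides $\ell$. As $\cO$ is a principal ideal domain, $\theta(g)$ is then represented by one of the units $\pm1,\pm\varepsilon$. It is positive at the definite place, which leaves $1$ and $-\varepsilon$. The norm of $-\varepsilon$ is $-1$, which is not a square in $\Q_2$, so $-\varepsilon$ is not a square in $\Q_2(\sqrt2)$. Therefore $\theta(g)=1$.
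\end{proof}

\subsection{Walls}

Fix $R\ge1$. Let $\ell\ge3$ be as in Lemma \ref{lem:spin} and satisfy
\begin{equation}\label{eq:level}
\ell^2>2(\cosh R+1).
\end{equation}
Put $\Gamma=\Gamma(\ell)$ and $N=\Gamma\backslash\Hy^n$. For $1\le j\le n$ and $u\in\Gamma e_j$, we call the hyperplane
\[
P_u=\{x\in\Hy^n:\kp xu=0\}
\]
a \emph{wall of colour $j$}. It is co-oriented by $u$.

\begin{lemma}\label{lem:wide}
Let $u\in\Gamma e_i$ and $v\in\Gamma e_j$, and suppose that $P_u$ and $P_v$ are at distance at most $R$. If $i=j$, then $u=v$. If $i\ne j$, then $\kp uv=0$.
\end{lemma}

\begin{proof}
The number $t=\kp uv-\delta_{ij}$ lies in $\ell\cO$, so $tt'\in\ell^2\Z$. The hypothesis gives $|\kp uv|\le\cosh R$. Since $u'$ and $v'$ are unit vectors for the definite form $q'$, we also have $|t'|\le2$. By \eqref{eq:level}, $t=0$. If $i=j$, then $u'$ and $v'$ are unit vectors with inner product $1$, so they are equal.
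\end{proof}

In particular the walls form a locally finite family. Call a point that lies on walls of all $n$ colours a \emph{vertex}. One vertex is the point $o$ common to $P_{e_1},\dots,P_{e_n}$.

\begin{lemma}\label{lem:vertex}
$\Gamma$ acts simply transitively on the vertices.
\end{lemma}

\begin{proof}
Let a vertex lie on the walls $P_{u_j}$, with $u_j\in\Gamma e_j$. By Lemma \ref{lem:wide}, the vectors $u_1,\dots,u_n\in\cO^{n+1}$ are orthonormal. They therefore span an orthogonal direct summand of $\cO^{n+1}$, whose complement is free of rank one. Choose its generator $u_0$ so that the matrix $g$ with columns $u_0,\dots,u_n$ has determinant $1$. Comparing Gram determinants gives $q(u_0)=-\varepsilon$, so $g\in\SO(q,\cO)$.

Modulo $\ell$ we have $u_j\equiv e_j$ for $j\ge1$. Orthogonality then shows that $u_0$ is congruent to a multiple of $e_0$, and $\det g=1$ shows that $u_0\equiv e_0$. Thus $g\in\Gamma$. By Lemma \ref{lem:spin}, $g$ takes $o$ to the given vertex. The action is free because $\Gamma$ is torsion-free.
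\end{proof}

The walls of colour $j$ are disjoint, co-oriented and more than $1$ apart, and their dual graph is a tree. So there is a unique continuous function $\psi_j:\Hy^n\to\R$ with $\psi_j(o)=0$ and the following two properties. Within distance $\frac12$ of a wall of colour $j$, it is an integer plus the signed distance to that wall. Outside these collars, it is locally constant. Note that $\psi_j(x)\in\Z$ exactly when $x$ lies on a wall of colour $j$.

The map $\psi=(\psi_1,\dots,\psi_n)$ satisfies $\psi(\gamma x)=\psi(x)+h(\gamma)$ for a homomorphism $h:\Gamma\to\Z^n$. Since $N$ is compact, it descends to a proper map
\[
\hat\psi:\hat N=\ker h\backslash\Hy^n\longrightarrow\R^n .
\]

\subsection{Preimages of cubical complexes}

Divide $\R^n$ into unit cubes with vertices in $\Z^n$. For a closed cube $\sigma$ of any dimension in this division, let $N_\sigma=\hat\psi^{-1}(\sigma)$. The walls through any point are mutually orthogonal. Hence $N_\sigma$ is a compact manifold with corners, of dimension $\dim\sigma$, and its boundary is the union of the $N_{\sigma'}$ over the facets $\sigma'$ of $\sigma$. Orient $\Hy^n$ so that $\psi$ preserves orientation at $o$, and give each $N_\sigma$ the preimage orientation.

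\begin{proposition}\label{prop:dom}
Let $C\subset\R^n$ be a finite connected cubical subcomplex. There is a component $Y$ of $\hat\psi^{-1}(C)$ for which $\hat\psi:Y\to C$ is a domination.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:vertex}, each point of $\Z^n$ has at most one preimage in $\hat N$, and the origin has one. The preimage of an edge is a compact $1$-manifold, so it has an even number of boundary points. It follows that each point of $\Z^n$ has exactly one preimage, and that the preimages of the two ends of an edge are joined by an arc lying over that edge.

These arcs define a map from the $1$-skeleton of $C$ into a single component $Y$ of $\hat\psi^{-1}(C)$. Its composition with $\hat\psi$ is homotopic to the inclusion of the $1$-skeleton, relative to the vertices. So $\hat\psi:Y\to C$ is surjective on fundamental groups.

Triangulate $Y$ so that each $N_\sigma\cap Y$, $\sigma\subset C$, is a subcomplex. Each is a union of components of $N_\sigma$; let $T(\sigma)$ be its fundamental chain. The description of $\partial N_\sigma$ shows that $T$ is a chain map from the cellular chains of $C$ to the singular chains of $Y$. The chain map $\hat\psi_\#T$ sends each vertex to itself, and each cube $\sigma$ to a chain in $\sigma$. By the acyclic carrier theorem, it is chain homotopic to the standard equivalence between the cellular and singular chains of $C$. Hence $\hat\psi_\#$ has a right inverse up to chain homotopy.
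\end{proof}

\section{Convex cocompact structures}

This section proves Theorem \ref{thm:main} and Corollary \ref{cor:main}. We keep the notation of section \ref{sec:walls}. Recall that a finitely generated subgroup of $\Gamma$ is \emph{convex cocompact} if its orbit map into $\Hy^n$ is a quasi-isometric embedding.

\begin{proposition}\label{prop:cc}
There is a constant $R_0$, depending only on $n$, with the following property. If $R\ge R_0$, $C$ is a finite cubical subcomplex of $\R^n$ and $Y$ is a component of $\hat\psi^{-1}(C)$, then $Y$ is aspherical and $\pi_1(Y)\to\Gamma$ is injective with convex cocompact image.
\end{proposition}

It is essential that $R_0$ does not depend on $C$. The proof rests on a uniform local statement.

Say that two points of $\Hy^n$ lie in the same \emph{face} if they have the same position relative to each wall: on it, on its positive side, or on its negative side. Faces are convex, and $\psi$ maps each face into the relative interior of a single cube. Therefore the closed set $\cY=\psi^{-1}(C)\subset\Hy^n$ is a union of faces. Put
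\[
\kappa=2n+1,\qquad s_0=\frac{R}{4n+4}.
\]

\begin{lemma}\label{lem:local}
Let $S\subset\cY$ be a non-empty set of diameter $s\le s_0$ in $\Hy^n$. The inclusion $S\to\cY$ is homotopic to a constant by a homotopy whose tracks have length at most $\kappa s$.
\end{lemma}

\begin{proof}
Fix $p\in S$, and let $B$ be the closed ball of radius $(2n+2)s$ about $p$. By Lemma \ref{lem:wide}, distinct walls that meet $B$ are orthogonal and have distinct colours. Let $P_1,\dots,P_r$, $r\le n$, be those that come within distance $s$ of $p$. Every point of $S$ is within $2s$ of each of them.

Move each point of $S$ along the perpendicular to $P_1$ until it reaches $P_1$, then along the perpendicular to $P_2$, and so on. Orthogonal projection to $P_i$ is $1$-Lipschitz, and it maps each wall orthogonal to $P_i$ into itself. So it does not increase the distance to any of $P_1,\dots,P_r$. Each move therefore has length at most $2s$, and all the moves take place in $B$.

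A move towards $P_i=P_u$ replaces $x$ by a positive multiple of $x-t\kp xu u$, for $0\le t\le1$. This does not change the position of the point relative to a wall orthogonal to $P_u$. Its position relative to $P_u$ can change only at $t=1$, and the walls that miss $B$ are never reached. Thus each move stays in the closure of the face in which it starts, and so in $\cY$.

After these moves, all the points lie on $P_1,\dots,P_r$ and on the same side as $p$ of every other wall. Hence they lie in a single face, which is convex and contained in $\cY$. They form a set of diameter at most $s$. Finish by moving them along geodesics to the image of $p$.
\end{proof}

\begin{proof}[Proof (Proposition \ref{prop:cc})]
Let $X$ be the universal cover of $Y$, with the length metric $d_X$ induced by the hyperbolic metric. It is a geodesic space on which $\pi_1(Y)$ acts freely, properly and cocompactly. The inclusion $Y\to\hat N$ lifts to an equivariant map $D:X\to\Hy^n$. This map preserves the lengths of paths, and it is a covering of a component of $\cY$. Write $d_{\Hy}$ for the distance in $\Hy^n$. In what follows, each requirement that $R$ be large depends only on $n$.

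\emph{Step 1: a local estimate.} Let $s_1=s_0/(2\kappa+1)$. We claim that
\begin{equation}\label{eq:local}
d_X(a,b)\le s_1\quad\Longrightarrow\quad d_X(a,b)\le2\kappa\,d_{\Hy}(Da,Db).
\end{equation}
Let $\alpha$ be a shortest path from $a$ to $b$. Lemma \ref{lem:local}, applied to $\{Da,Db\}$, gives a path $\beta$ in $\cY$ from $Da$ to $Db$ of length at most $2\kappa\,d_{\Hy}(Da,Db)$. The loop formed by $D\alpha$ and $\beta$ has length at most $(2\kappa+1)s_1=s_0$. By the same lemma it is null-homotopic in $\cY$. So $\beta$ lifts to a path from $a$ to $b$, which proves \eqref{eq:local}.

\emph{Step 2: convex cocompactness.} By \eqref{eq:local}, $D$ maps each shortest path in $X$ to a path that is $2\kappa$-bi-Lipschitz on every interval of length $s_1$. We use the local-to-global principle for quasi-geodesics \cite[Chapitre 3, Th\'eor\`eme 1.4]{CDP}. It provides constants $L,\lambda,\nu$, depending only on $\kappa$, such that when $s_1\ge L$ every such path in $\Hy^n$ has length at most $\lambda$ times the distance between its ends, plus $\nu$. For large $R$ we therefore have
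\[
d_{\Hy}(Da,Db)\le d_X(a,b)\le\lambda\,d_{\Hy}(Da,Db)+\nu\qquad\text{for all }a,b\in X.
\]
We may also assume that $s_1\ge\nu$. Then $Da=Db$ implies $d_X(a,b)\le s_1$, and so $a=b$ by \eqref{eq:local}. Thus $D$ is an injective equivariant quasi-isometric embedding. It follows that $\pi_1(Y)\to\Gamma$ is injective with convex cocompact image. It also follows that $X$ is $\delta$-hyperbolic, with $\delta$ depending only on $n$ \cite[III.H.1.9]{BH}.

\emph{Step 3: asphericity.} Lifting the homotopy of Lemma \ref{lem:local} gives the following filling property. A map $S^j\to X$, $j\ge1$, whose image has diameter $s\le s_0$ extends over the ball, with image of diameter at most $(2\kappa+1)s$. For $j=0$ the same holds by using a shortest path.

Let $g:S^k\to X$ be continuous, with $1\le k\le n$. Triangulate $S^k$ so that the image of each simplex has diameter at most $1$. Fix $p\in X$ and a positive integer $t_*\ge\max_z d_X(p,g(z))$. For each vertex $v$, choose a shortest path from $p$ to $g(v)$. For $t=0,\dots,t_*$, let $\bar g(v,t)$ be the point of that path at distance $\min\{t,d_X(p,g(v))\}$ from $p$.

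In a $\delta$-hyperbolic space, two shortest paths from $p$ whose ends are at most $1$ apart remain, at equal times, within a distance that depends only on $\delta$. So $\bar g$ maps the vertices of each prism $\Delta\times[t,t+1]$, $\Delta$ a simplex of $S^k$, to a set whose diameter is bounded in terms of $n$.

Put $\bar g=p$ on $S^k\times\{0\}$ and $\bar g=g$ on $S^k\times\{t_*\}$. Extend $\bar g$ over the remaining cells of $S^k\times[0,t_*]$, in order of dimension, using the filling property. There are at most $n+1$ stages, and each multiplies the bound on the diameters of the images of cells by a factor that depends only on $n$. So every stage can be carried out if $R$ is large. Hence $\pi_k(X)=0$ for $k\le n$. Since $X$ is a complex of dimension at most $n$, it is contractible.
\end{proof}

The last ingredient is the following result, which we state for the group at hand.

\begin{theorem*}[Bergeron--Haglund--Wise {\cite[Theorem 1.4]{BHW}}]
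There is a congruence subgroup $\Gamma_0$ of $\SO(q,\cO)$ such that every geometrically finite subgroup of $\Gamma_0$, and in particular every convex cocompact one, is a retract of a subgroup of finite index in $\Gamma_0$.
\end{theorem*}

See also \cite[Theorem 1.3]{CDW} for virtual retractions in the general setting of virtually special cube complexes.

\begin{proof}[Proof (Theorem \ref{thm:main})]
Take $R=\max\{R_0,1\}$. Choose $\ell\ge3$ that satisfies Lemma \ref{lem:spin} and \eqref{eq:level}, and for which $\Gamma=\Gamma(\ell)$ lies in $\Gamma_0$. Let $M_n$ be the manifold that Theorem \ref{thm:bundle} associates with $N=\Gamma\backslash\Hy^n$. Since $d=2$, its dimension is $n+2(n+1)^2$. Its geodesic flow is completely integrable, and the integrals pull back to every finite cover. This proves (i).

Let $K\subset\R^n$ be a compact connected polyhedron. It is a retract of one of its neighbourhoods. After dilating $K$, we may assume that this neighbourhood contains the union $C$ of the closed unit cubes that meet $K$. Then $C$ is a finite connected cubical complex that retracts onto $K$.

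Let $Y\to C$ be the domination given by Proposition \ref{prop:dom}. By Proposition \ref{prop:cc}, $\pi_1(Y)$ is a convex cocompact subgroup of $\Gamma$. It is thus a retract of a subgroup of finite index in $\Gamma_0$. Intersecting that subgroup with $\Gamma$, we obtain a subgroup $\Gamma_1$ of finite index in $\Gamma$ that contains $\pi_1(Y)$ and retracts onto it.

Let $N_1=\Gamma_1\backslash\Hy^n$. The map $Y\to N$ lifts to $N_1$. Since $Y$ is aspherical, the retraction of groups is induced by a map $N_1\to Y$, and the composition $Y\to N_1\to Y$ is homotopic to the identity. Finally, let $M\to N_1$ be the pull-back of the torus bundle $M_n\to N$. Then $M$ is a finite cover of $M_n$, and $M\to N_1$ has a section. Each of the maps
\[
M\longrightarrow N_1\longrightarrow Y\longrightarrow C\longrightarrow K
\]
is a domination, and therefore so is their composition. This proves (ii).
\end{proof}

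\begin{proof}[Proof (Corollary \ref{cor:main})]
A finite CW complex of dimension $k$ is homotopy equivalent to a finite simplicial complex of dimension at most $k$. The latter embeds in $\R^n$ with $n=2k+2$. Let $M$ be the cover of $M_n$ constructed in the preceding proof. Items (i) and (ii) follow from the definition of a domination. Since $n$ is even, (iii) is Theorem \ref{thm:bundle}(iii) applied to $N_1$.
\end{proof}

\end{document}
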